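# Algebraic bound on the positional order of a two-dimensional electron system: Classical and quantum cases

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that electrons in a plane with the unscreened $1/r$ repulsion have at most quasi-long-range positional order at every temperature $T>0$. Correlations of a density wave with wave vector $G$ decay at least as fast as $r^{-\eta}$, with $\eta=cT|G|^2$, uniformly in the system size. The theorem holds for quantum electrons in any uniform magnetic field. It is uniform in Planck's constant and so includes the classical system. No assumption is made about screening, elasticity or defects. Orientational order is not settled.

## 1. Introduction

Electrons freeze into a Wigner solid when their repulsion dominates their kinetic energy [1]. A classical layer of density $n$ is governed by the coupling $\Gamma=(e^2/4\pi\epsilon)\sqrt{\pi n}/k_BT$, and is observed to freeze near $\Gamma=137$ [2]. Muto and Aoki [3] simulated 900 classical electrons. They found indications that the positional correlation of the solid decays as a power, while the orientational one tends to a constant. They inferred that Mermin's theorem extends to the $1/r$ interaction.

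Earlier theory falls into two groups. (i) For short-range forces, crystalline order was excluded by Mermin [4], who also outlined the quantum case, and in greater generality in [5,6]. The quantitative bounds in these works are logarithmic in the size. (ii) For the $1/r$ force, Mermin's inequality is inconclusive [7], and the transverse-mode arguments of [8,9] stop short of a proof. The closest rigorous result is Leblé's translation invariance of the classical plasma with logarithmic interaction [10]. Also known are a high-temperature fluid phase for that plasma [11] and local energy bounds for classical Riesz gases [12]. We know of no published proof that the $1/r$ system lacks crystalline order.

Here we prove this with a power-law rate, for both classical and quantum electrons. The method adapts the imaginary rotation of McBryan and Spencer [13], used for quantum lattice systems by Koma and Tasaki [14], through a complex distortion of space as in Hunziker [15]. Divergence-free displacements are taken from [8–10]. The main work is to bound the free-energy cost of the distortion. For this we combine the energy–entropy inequality [16] with a maximum principle for the electric potential, related in spirit to Thoma's classical estimates [17].

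## 2. Analytical Method

**The system.** We use units with $n=e^2/4\pi\epsilon=k_B=1$, so $\Gamma=\sqrt\pi/T$. There are $N$ fermions, with one or two spin states, on a rectangular torus $\mathbb T$ of area $N$ and sides $L=L_1\le L_2\le2L$. With a uniform background, the Hamiltonian is, up to a constant,

$$H=\sum_j\big(\lambda\mathbf p_j^2+U(x_j)\big)+\sum_{i<j}v(x_i-x_j),\qquad v(x)=\frac1N\sum_{q\ne0}\frac{2\pi}{|q|}e^{iq\cdot x}.$$

Here $\lambda=\hbar^2/2m$, $\mathbf p=-i\nabla-\mathbf a$, and $\operatorname{curl}\mathbf a=B$ is constant with $BN\in2\pi\mathbb Z$. Brackets $\langle\cdot\rangle$ denote the canonical Gibbs state. Fix any $A\ge1$ with

$$T,\quad\lambda,\quad\lambda|B|,\quad\|U\|_\infty\ \le A .$$

Constants $c,C$ depend only on $A$, and $C_p$ also on an integer $p$. Constants $c_*,C_*$ may also depend on $T$, on the observable, and on an upper bound for $\lambda B^2$. None depends on $N$ or otherwise on $\lambda$.

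Let $|x|$ be the distance to $0$ on $\mathbb T$. By the Ewald representation and scaling, $v-1/|x|$ is uniformly smooth near $0$ and $v\ge-C/L$. Also, $v$ extends holomorphically to $x+z$ for $|z|\le c|x|$, with

$$|\nabla^pv(x+z)|\le C_p|x|^{-1-p}.\tag1$$

Finally $|D|v=2\pi(\delta-1/N)$, where

$$|D|f(x)=\frac1{2\pi}\,\mathrm{p.v.}\!\int_{\mathbb R^2}\frac{f(x)-f(x+z)}{|z|^3}\,dz .$$

**Density waves.** Fix a unit vector $e$, a number $\kappa>0$ and an integer $\ell_0\ge1$. Let $f$ be a function on $(\mathbb R^2)^{\ell_0}$ whose Fourier transform is smooth and compactly supported in $\{(q_1+\dots+q_{\ell_0})\cdot e\ge\kappa\}$. Periodize $f$ and put

$$\varrho_x=\sum_{j_1,\dots,j_{\ell_0}}f(x_{j_1}-x,\dots,x_{j_{\ell_0}}-x).$$

For $\ell_0=1$ and $\hat f$ concentrated near $G$, this is the local positional order parameter of [3] with a smooth window. Larger $\ell_0$ covers many-body density waves. The structure factor is $S(q)=N^{-1}\langle|\sum_je^{iq\cdot x_j}|^2\rangle$.

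**The deformation.** Let $D$ be the closed disc with centre $x_0$ and radius $R\le L/4$, and assume $U=0$ on $D$. Given $\varepsilon>0$, choose $r_0\ge\max(1,\varepsilon^2\sqrt\lambda|B|)$ so large that $\varepsilon/r_0$ and $\varepsilon^2/\sqrt{r_0}$ are below small constants depending on $A$. Let $K$ be the largest integer with $2^Kr_0\le R$, or $K=0$ if $R<r_0$.

Fix a smooth divergence-free field $\xi_*$ equal to $e$ for $|x|\le1$ and to $0$ for $|x|\ge2$. Define

$$\xi_m(x)=\varepsilon\,\xi_*\Big(\frac{x-x_0}{2^mr_0}\Big),\qquad \xi=\sum_{m=0}^{K-1}\xi_m,\qquad\zeta=\sum_{m=0}^{K-1}(\xi_m\cdot\nabla)\xi_m .$$

Put $r(x)=r_0+|x-x_0|$. Let $w=\varepsilon^2/r^2$ for $|x-x_0|\le2^Kr_0$, and $w=0$ elsewhere. The gradients $\nabla\xi_m$ live in disjoint annuli. Hence $\xi(x_0)=\varepsilon Ke$, $\operatorname{div}\zeta=-2\det\nabla\xi$, and

$$|\nabla^{p+1}\xi|\le\frac{C_p\varepsilon}{r^{p+1}},\qquad|\nabla^p\zeta|\le\frac{C_p\varepsilon^2}{r^{p+1}},\qquad|\xi(x)-\xi(y)|\le C\varepsilon\log\Big(1+\frac{|x-y|}{\min(r(x),r(y))}\Big).\tag2$$

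Let $\Theta$ be a diffeomorphism equal to the identity outside $D$, with Jacobian $J_\Theta=1+\operatorname{curl}\alpha$ and $\alpha$ supported in $D$. Apply $\psi\mapsto J_\Theta^{1/2}\psi\circ\Theta$ to each electron, followed by a gauge transformation in $D$. This unitary map turns $H$ into an operator $H_\Theta$ with the same $U$, the pair potential $v(\Theta x-\Theta y)$, and the one-body kinetic form

$$\lambda\int\big[\overline{\mathbf p\psi}-(B\alpha+i\mathbf c)\bar\psi\big]\cdot\mathsf g\,\big[\mathbf p\psi-(B\alpha-i\mathbf c)\psi\big].\tag3$$

Here $\mathsf g=(\nabla\Theta^{\mathsf T}\nabla\Theta)^{-1}$ and $\mathbf c=\frac12\nabla\log J_\Theta$.

We use two choices, writing $\zeta^\perp=(-\zeta_2,\zeta_1)$:

$$\Phi_t=x+t\xi,\quad\alpha=-\tfrac{t^2}2\zeta^\perp;\qquad\qquad\Psi=x+\tfrac12\zeta,\quad\alpha=\tfrac12\zeta^\perp+\tfrac14\zeta_1\nabla\zeta_2 .$$

The first is continued to $t=i$. The map $\Phi=\Phi_i$ has the *real* Jacobian $1+\frac12\operatorname{div}\zeta$, so it changes the magnetic field slightly. The real map $\Psi$ will serve to undo that change.

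For an arbitrary point $y_0$, put

$$\omega(x)=(1+|x-x_0|)^{-3}+(1+|x-y_0|)^{-3},\qquad\Omega=\sum_j\omega(x_j).$$

With $\mathbf p'=\mathbf p-\frac B2\zeta^\perp$ and a large constant $C_0$, define

$$H'=\sum_j\big[\lambda\mathbf p'(1-C_0w)\mathbf p'+U-C_0(w+\omega)\big]_j+\sum_{i<j}\operatorname{Re}v(\Phi x_i-\Phi x_j).$$

**Lemma 1.** *Let $F$ be a bounded function of the positions of the electrons outside $D$. Then*

$$\big|\operatorname{Tr}\varrho_{x_0}Fe^{-H/T}\big|\le\sup_X\big|\varrho_{x_0}(\Phi X)F(X)e^{-\Omega(X)}\big|\;\operatorname{Tr}e^{-H'/T}.$$

*Proof.* By (1), the deformed pair potential is bounded by $C/|x-y|$, which is infinitesimally form-bounded. Thus the operators $H_t=H_{\Phi_t}$, $|t|<2$, form a holomorphic family of type (B) [18].

At $t=i$ the symmetric matrix $\mathsf g$ satisfies $|\operatorname{Re}\mathsf g-1|\le Cw$ and $|\operatorname{Im}\mathsf g|\le C\sqrt w$. Also $|\mathbf c|\le Cw$. Conjugation by $e^{s\Omega}$, $0\le s\le1$, adds $is\nabla\omega\,\bar\psi$ and $is\nabla\omega\,\psi$ to the two brackets in (3). The terms linear in both $\nabla\omega$ and $\mathbf p'\psi$ enter the real part only through $\operatorname{Im}\mathsf g$. Since $|\nabla\omega|^2\le C\omega$, Cauchy–Schwarz gives, as forms,

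$$\operatorname{Re}\big(e^{s\Omega}H_ie^{-s\Omega}\big)-T\Omega\ \ge\ H'.$$

Let $E_1'\le E_2'\le\cdots$ be the eigenvalues of $H'$. Evolve any $m$ vectors by $e^{\tau T\Omega}e^{-\tau H_i}$ for $0\le\tau\le1/T$. By the last inequality and the min–max principle, their Gram determinant has logarithmic derivative at most $-2\sum_{l\le m}E_l'$. So the product of the $m$ largest singular values of $e^\Omega e^{-H_i/T}$ is at most $\prod_{l\le m}e^{-E'_l/T}$. Weak log-majorization gives

$$\|e^\Omega e^{-H_i/T}\|_1\le\operatorname{Tr}e^{-H'/T}.$$

The same argument with $\Omega=0$ bounds $\|e^{-H_t/T}\|_1$ locally uniformly in $t$. Hence $\operatorname{Tr}\varrho_{x_0}(\Phi_tX)Fe^{-H_t/T}$ is holomorphic. It is constant for real $t$ by unitary equivalence, so it has the same value at $t=i$. ∎

## 3. Results and Discussions

**Theorem.** *There is $c_A>0$, depending only on $A$, such that the following hold with $\eta=c_AT\kappa^2$.*

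*(a) If $R\le L/4$ and $U=0$ on $D$, every function $F$ of the positions outside $D$ with $|F|\le1$ satisfies*

$$|\langle\varrho_{x_0}F\rangle|\le C_*(1+R)^{-\eta}.$$

*(b) If $U=0$ and $\ell_0=1$, then for all $x,y$,*

$$|\langle\varrho_x\overline{\varrho_y}\rangle|\le C_*(1+|x-y|)^{-\eta}.$$

*(c) Let $U=0$, $G\ne0$ and $\kappa=|G|/2$. Every allowed wave vector with $|q-G|\le|G|/4$ satisfies*

$$S(q)\le C_*\int_{\mathbb T}(1+|x|)^{-\eta}dx .$$

*This is $O(L^{2-\eta})$ for $\eta<2$ and is bounded for $\eta>2$.*

*The same statements hold for classical electrons.*

The claims are trivial for bounded $L$, so we take $L$ large. In view of Lemma 1, the task is to compare $H'$ with $H$. We first prove local bounds in the Gibbs state of $H'$, which is not translation invariant.

### Local bounds

Let $P_z(x)=z/[2\pi(|x|^2+z^2)^{3/2}]$, and let $m(dz)=\frac32z^{-5/2}dz$ on $[1,\infty)$. Define $\gamma$ and $u$ as the periodizations of

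$$\int P_z\,m(dz)\qquad\text{and}\qquad\int\Big(\frac1{|x|}-\frac1{\sqrt{|x|^2+z^2}}\Big)m(dz).$$

Then $\int\gamma=1$, $\int u=6\pi$, and

$$\gamma\asymp(1+|x|)^{-3},\qquad u\asymp|x|^{-1}(1+|x|)^{-3/2},\qquad v=\bar v+u-6\pi/N,$$

where $\bar v=\gamma*v$. The kernel $\bar v$ is positive definite and bounded, and $|\nabla\bar v|\le C(1+|x|)^{-2}$.

The slow tail of $u$ is chosen to dominate the effect of the deformation. Write $k_\Theta(x,y)=\operatorname{Re}v(\Theta x-\Theta y)-v(x-y)$. The first-order Taylor term of $v(\Phi x-\Phi y)$ is imaginary. So (1) and (2) give, with $d=|x-y|$,

$$|k_\Phi|\le C\varepsilon^2d^{-3}\log^2(1+d/r_0)\le C\varepsilon^2r_0^{-1/2}u\le\tfrac12u .\tag4$$

As an auxiliary device we let the particle number $M$ vary. For $N\le N_1\le1.1N$ set

$$\theta(M)=\tfrac12(M-N_1)^2+3\pi M(M-1)/N-\mu M,\qquad\mu=T\log\lambda .$$

Call an operator on Fock space *admissible* if it has the form

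$$\mathcal H=\sum_j\big[\lambda\mathbf p\,\tau\,\mathbf p+U\big]_j+\sum_{i<j}\big[v(x_i-x_j)+k(x_i,x_j)\big]+\theta(M).$$

Here $\frac12\le\tau(x)\le1$, $|U|\le A+3C_0$, and $k$ is symmetric with $|k|\le u/2$. The magnetic field may vary but is bounded by $2A/\lambda$. Both $H+\theta$ and $H'+\theta$ are admissible. Let $\mathbb E$ and $\mathbb P$ refer to the Gibbs state of $\mathcal H$.

For a configuration $X$ put

$$V(y)=\sum_jv(y-x_j)+M-N_1,\qquad h=\gamma*V,\qquad W(y)=\sum_ju(y-x_j).$$

Thus $V=h+W-6\pi M/N$. Adding an electron at $y$ changes the potential energy by $\mathcal V(y)-\mu$, where

$$h+\tfrac12W-C\ \le\ \mathcal V\ \le\ h+\tfrac32W+C.\tag5$$

Let $W_j$ and $\mathcal V_j$ be the values at $x_j$ for the configuration $X\setminus x_j$. For a disc $Q$, let $\mathcal N_Q$ be its number of electrons, $x_Q$ its centre, and $2Q$ the concentric closed disc of twice the radius.

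**Lemma 2.** *For every admissible $\mathcal H$ and every unit disc $Q$,*

$$\mathbb E\Big[\Big(\int_Q|V|\Big)^2+(M-N_1)^2+\mathcal N_Q^2+\sum_{x_j\in Q}W_j+\lambda\sum_j\mathbf p_j1_Q(x_j)\mathbf p_j\Big]\le C .$$

*Moreover, $\mathbb P(M=N)\ge c_*$ if $N_1=N+C_1$ for a suitable constant integer $C_1$.*

*Proof.* Let $\psi_l$, $E_l$ and $\pi_l$ be the eigenvectors, energies and Gibbs weights, and let $\mathcal H[\cdot]$ denote the quadratic form. Insert $x\ge-Te^{-x/T}$, with $x=E_m-E_l-\nu$, into the eigenfunction expansion. For any real $\nu$ this gives the energy–entropy inequality

$$\sum_l\pi_l\big(\mathcal H[\mathsf A\psi_l]-E_l\|\mathsf A\psi_l\|^2\big)\ge\nu\,\mathbb E\,\mathsf A^*\mathsf A-Te^{\nu/T}\,\mathbb E\,\mathsf A\mathsf A^*.\tag6$$

We also use the localization identity, valid for real Lipschitz $\chi$:

$$\mathcal H[\chi\psi_l]-E_l\|\chi\psi_l\|^2=\lambda\sum_i\int\tau(x_i)|\nabla_i\chi|^2|\psi_l|^2.$$

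Below, $\chi$ is a symmetric Lipschitz function of the configuration with $0\le\chi\le1$, and $\mathsf c,\mathsf c^*$ are annihilation and creation operators.

*Removing an electron.* Let $\phi$ be a smooth real function on $\mathbb T$, and let $e_\alpha$ be the eigenbasis of $\lambda\mathbf p^2$, with eigenvalues $\epsilon_\alpha$. Apply (6) to $\mathsf A=\chi\,\mathsf c(\phi e_\alpha)$ with parameter $\mu-\nu-\epsilon_\alpha/4$, and sum over $\alpha$.

Put $F_j=\phi(x_j)\chi(X\setminus x_j)$. By Parseval, the left side is the localization error of the $F_j$ minus the energy of electron $j$ in the states $F_j\psi_l$. On the right, $\mathsf A\mathsf A^*\le\|\phi e_\alpha\|^2\chi^2$. The diamagnetic inequality bounds the diagonal of $e^{-\lambda\mathbf p^2/4T}$ by $C(T/\lambda+1)$, and $e^{\mu/T}=\lambda$. The terms $\mu F_j^2$ cancel, leaving

$$\sum_j\mathbb E\,F_j\big(\tfrac\lambda4\mathbf p_j^2+\mathcal V_j-\nu\big)F_j\le\lambda\sum_{i,j}\mathbb E|\nabla_iF_j|^2+Ce^{-\nu/T}\,\mathbb E\chi^2\int\phi^2.\tag7$$

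*Inserting an electron.* Let $Q$ have a fixed small radius $r_1$. Suppose $\chi$ vanishes whenever $2Q$ is occupied. For $y\in Q$, take a normalized wave packet $g_y$ supported within distance $r_1\min(1,\sqrt\lambda)$ of $y$. Working in the radial gauge about $y$, we can choose it with kinetic energy at most $C$.

Apply (6) to $\mathsf A=\mathsf c^*(g_y)\chi$ with parameter $-\mu-\nu$, and average over $y\in Q$. There are no exchange terms, since the packet is put in an empty disc. For the same reason, at most one $x_j\in2Q$ can have $\chi(X\setminus x_j)\ne0$. Cauchy–Schwarz therefore bounds the average of $\mathbb E\,\mathsf A\mathsf A^*$ by $\min(1,\lambda)$. We obtain

$$\mathbb E\,\chi^2\big(-\sup_{2Q}\mathcal V-\nu-C\big)\le\lambda\sum_i\mathbb E|\nabla_i\chi|^2+Ce^{-\nu/T}.\tag8$$

*A barrier.* Put

$$b(x)=\delta\Big(1+\sum_{l=1,2}L_l^2\sin^2(\pi x^{(l)}/L_l)\Big)^{1/4}\asymp\delta(1+|x|)^{1/2}.$$

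This function is uniformly $\frac12$-Hölder and has bounded first and second derivatives. Hence $|\gamma*b-b|\le C$, and we may fix $\delta>0$ so that $\big||D|b\big|<\pi$.

We write $[\cdot]_0^1$ for truncation to $[0,1]$. Sums over $Q$ run over a grid of discs with mesh comparable to, and smaller than, their radius.

*Step 1: the negative part of $V$.* Suppose $V(x)<0$. Since $v\ge-C/L$, this forces $M\le2N$. Let $y$ minimize $V+b(\cdot-x)$. Averaging the minimality inequality against $\gamma(\cdot-y)$ gives $h(y)\ge V(y)-C$, and hence $W(y)\le C$.

All electrons are therefore at distance at least some constant $c_1$ from $y$. Within distance $c_1/2$ of $y$ we have $W\le C_2$ and $|\nabla^2V|\le CW$. Also $\nabla V(y)=-\nabla b(y-x)$ is bounded, and $h\le V+12\pi$. So some grid disc $Q$ of radius $r_1=c_1/8$ satisfies

$$\max_{2Q}W\le C_2,\qquad Y_Q:=-\max_{2Q}h\ \ge\ V_-(x)+b(x_Q-x)-C.\tag9$$

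For a fixed $Q$ and large $t$, put

$$\vartheta=\big[\min(Y_Q-t,\ C_2+1-\max_{2Q}W)\big]_0^1 .$$

On its support $2Q$ is empty, $\sum_i|\nabla_i\vartheta|^2\le C$, and $\sup_{2Q}\mathcal V\le-t+C$ by (5). Inequality (8) with $\chi=\vartheta^p$ and $\nu=t/2$ gives

$$(t/2-C)\,\mathbb E\vartheta^{2p}\le Cp^2\,\mathbb E\vartheta^{2p-2}+Ce^{-t/2A}.$$

By Hölder's inequality, $\mathbb E\vartheta^{2p}\le C_pt^{-p}$. A union bound in (9) now yields, for $p>4$,

$$\mathbb P(V_-(x)>t)\le C_p\sum_Q\big(t+c|x_Q-x|^{1/2}\big)^{-p}\le C_pt^{4-p}.$$

Thus all moments of $V_-(x)$ are bounded uniformly in $x$. The same holds for $Z_Q=(\gamma*V_-)(x_Q)$, and for $(N_1-M)_+$, which is at most the spatial mean of $V_-$.

*Step 2: particle number and local energy.* From now on $Q$ is a unit disc. On $2Q$ we have $h\ge-CZ_Q$, and deleting one electron changes $h$ by at most $C$. Take $\phi=1$ on $Q$, supported in $2Q$. Then (5) and (7), with $\chi=1$ and $\nu=0$, give

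$$\mathbb E\Big[\lambda\sum_j\mathbf p_j1_Q\mathbf p_j+\sum_{x_j\in Q}W_j\Big]\le C+C\,\mathbb E\,\mathcal N_{2Q}(1+Z_Q).$$

The left side is at least $c\,\mathbb E\,\mathcal N_Q(\mathcal N_Q-1)$. The finite number $n_*=\sup_Q(\mathbb E\mathcal N_Q^2)^{1/2}$ therefore satisfies $n_*^2\le C(1+n_*)$. This bounds the last three terms in the lemma.

*Step 3: occupied discs rarely have high potential.* Put $\vartheta=[t^{-1}\min_{2Q}h-1]_0^1$. Use (7) with $\chi=\vartheta^p$, $\nu=t/2$ and $\phi=\phi_0^p$, where $\phi_0$ is a cutoff as in Step 2.

On the support of $F_j$ we have $\mathcal V_j\ge t+\frac12W_j-C$. Since $|\nabla\bar v|^2\le C(1+|x|)^{-4}$, we also have $\sum_{i\ne j}|\nabla_i\vartheta|^2\le Ct^{-2}W_j$ there. Young's inequality gives

$$Cp^2t^{-2}\vartheta^{2p-2}\le\tfrac12\vartheta^{2p}+C_pt^{-2p},\qquad C|\nabla\phi|^2\le\tfrac t4\phi^2+C_pt^{1-p}1_{2Q}.$$

The first term of each bound is absorbed on the left of (7), and Step 2 controls the second. Hence $\sum_j\mathbb EF_j^2\le C_pt^{-p}$ for large $t$, and so

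$$\mathbb P\big(\mathcal N_Q\ge1,\ \min_{2Q}h\ge t\big)\le C_pt^{-p}.\tag{10}$$

*Step 4: the positive part of $V$.* Let $\varphi$ be a smooth probability density supported in the unit disc and positive for $|x|\le\frac12$. Put $\tilde V=\varphi*V$. If $M<N/2$, then $\tilde V\le CM\le C(N_1-M)$, which Step 1 controls.

Otherwise, let $y$ maximize $\tilde V-b(\cdot-x)$. At a maximum $|D|$ is nonnegative, so

$$2\pi\Big(\sum_j\varphi(y-x_j)-\frac MN\Big)=|D|\tilde V(y)>-\pi .$$

Thus an electron lies within distance 1 of $y$. Let $Q$ be a grid disc containing it. For every $y'\in2Q$,

$$\tilde V(y)\le C(\gamma*V_+)(y')\le C\big(h(y')+CZ_Q\big).$$

Consequently, for some occupied $Q$,

$$\tilde V(x)\le C\big(\min_{2Q}h\big)_++CZ_Q-b(x_Q-x)+C .$$

By (10), Step 1 and the same union bound, $\tilde V_+(x)$ has bounded moments. Since $\varphi*|V|=\tilde V+2\varphi*V_-$, so does $\int_Q|V|$. So does $M-N_1$, which is the spatial mean of $V$.

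*Step 5: the neutral sector.* The constants so far do not depend on $N_1$. By Chebyshev's inequality we can choose $C_1$ so that some $M_0\in[N,N+2C_1]$ has probability at least $c$.

For $M'>N$, apply (7) with $\phi\equiv1$ and with $\chi$ the indicator of $M'-1$ particles. Positive definiteness of $\bar v$ and (5) give $\sum_j\mathcal V_j\ge-CM'$. Taking $\nu=-C-1$ yields

$$\mathbb P(M=M')\le Ce^{C/T}\,\mathbb P(M=M'-1).$$

At most $2C_1$ such steps lead from $M_0$ to $N$. ∎

### Cost of the deformation

**Lemma 3.** *There is $\Lambda$, depending only on $A$, such that in the $N$-particle space*

$$\operatorname{Tr}e^{-H'/T}\le C_*\,e^{\Lambda\varepsilon^2(K+1)/T}\operatorname{Tr}e^{-H/T}.$$

*Proof.* Let $\Xi$ and $\Xi'$ be the Fock-space partition functions of $H+\theta$ and $H'+\theta$. By the last assertion of Lemma 2, the ratio of the two canonical traces is at most $C_*\Xi'/\Xi$.

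Let $\mathbb E$ now refer to $H'+\theta$. Since $H_\Psi$ is unitarily equivalent to $H$, the Gibbs variational principle gives

$$T\log(\Xi'/\Xi)\le\mathbb E(H_\Psi-H').$$

For $\Theta=\Psi$ in (3) we have $|\mathsf g-1|+|\mathbf c|\le Cw$. The vector potential differs from that of $H'$ by $\frac B4\zeta_1\nabla\zeta_2$, and

$$\lambda|B\zeta_1\nabla\zeta_2|^2\le C\lambda B^2\varepsilon^4r_0^{-2}w^2\le Cw^2 .$$

Therefore

$$H_\Psi-H'\le C\sum_j\big[\lambda\mathbf p'w\mathbf p'+w+\omega\big]_j+\sum_{i<j}(k_\Psi-k_\Phi)(x_i,x_j).$$

We have $\sum_Q\sup_Qw\le C\varepsilon^2(K+1)$. By Lemma 2, the one-body part thus has expectation at most $C\varepsilon^2(K+1)+C$. It remains to prove, for $\Theta=\Phi$ and $\Theta=\Psi$,

$$\mathbb E\Big|\sum_{i<j}k_\Theta(x_i,x_j)\Big|\le C\varepsilon^2(K+1).\tag{11}$$

*Subtracting the background.* Write $J_\Theta=1+\jmath$. In both cases $\jmath$ is real, $|\jmath|\le Cw$ and $\int\jmath=0$. Also $|v*\jmath|\le C\varepsilon^2/r_0\le1$.

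A change of variables, continued analytically in the case of $\Phi$, gives $\int v(\Theta x-\Theta y)J_\Theta(y)\,dy=0$. With $\sigma=\sum_j\delta_{x_j}-J_\Theta\,dx$, it follows that

$$\sum_{i<j}k_\Theta=\frac12\iint_{x\ne y}k_\Theta\,d\sigma\,d\sigma-\int\jmath V+\frac12\int\jmath\,(v*\jmath).$$

The last two terms satisfy the required bound by Lemma 2.

*Kernel bounds.* Put

$$d=|x-y|,\quad r=\min(r(x),r(y)),\quad\ell_x=\min(d,r(x)),\quad\ell_y=\min(d,r(y)).$$

Writing $\Delta\xi=\xi(x)-\xi(y)$, and similarly for $\zeta$, we have

$$k_\Phi=-\int_0^1(1-s)\operatorname{Re}\nabla^2v(x-y+is\Delta\xi)[\Delta\xi,\Delta\xi]\,ds,$$

$$k_\Psi=\frac12\int_0^1\nabla v\big(x-y+\tfrac s2\Delta\zeta\big)\cdot\Delta\zeta\,ds .$$

By (2), $|\Delta\xi|\le C\varepsilon\log(1+d/r)$ and $|\Delta\zeta|\le C\varepsilon^2d/[r(r+d)]$. Each derivative in $x$ or $y$ multiplies these bounds, and the bounds (1), by at most $C/\ell_x$ or $C/\ell_y$. Since $\log^2(1+d/r)\le Cd^2/[r(r+d)]$, we get for $p,q\le2$

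$$|\nabla_x^p\nabla_y^qk_\Theta|\le C\,\mathfrak a\,\ell_x^{-p}\ell_y^{-q},\qquad\mathfrak a=\frac{\varepsilon^2}{r\,d\,(r+d)}.\tag{12}$$

The kernel vanishes unless one of the two points lies in the support of $w$.

Split $k_\Theta$ smoothly into parts supported in $d\le2$ and $d\ge1$. The first is bounded by $C(w(x)+w(y))/d$. Its contribution is at most

$$C\sum_Q\sup_Qw\,\Big(1+\mathcal N_Q+\sum_{x_j\in Q}W_j\Big),$$

which Lemma 2 controls.

*The long-range part.* Suppose $g$ is supported in a disc with centre $z$ and radius $\ell\in[c,L/4]$, and $|\nabla^pg|\le\ell^{-p}$ for $p\le2$. The integral formula for $|D|$ gives $\big||D|g\big|\le C\ell P_\ell(\cdot-z)$, with $P_\ell$ periodized. Since

$$\sigma=\frac1{2\pi}|D|(V-v*\jmath)+\frac{M-N}N\,dx,$$

we obtain

$$\Big|\int g\,d\sigma\Big|\le C\ell\,\mathcal A_\ell(z),\qquad\mathcal A_\ell=1+|M-N|+P_\ell*|V| .\tag{13}$$

Lemma 2 and Minkowski's inequality give $\mathbb E\mathcal A_\ell(z)^2\le C$.

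Take a Whitney partition of unity on $\{d\ge1\}$, subordinate to products of discs of radii $c\ell_x$ and $c\ell_y$ with bounded overlap. It exists because $\ell_x$ and $\ell_y$ change by at most a constant factor on each such product. Applying (13) in each variable and using (12), each piece contributes at most $C\mathfrak a\ell_x\ell_y$ in expectation. Each piece has volume comparable to $\ell_x^2\ell_y^2$.

By symmetry suppose $r=r(x)$. Then $\ell_y\ge d/2$ and $\ell_x\ge dr/(d+r)$, so $\mathfrak a/(\ell_x\ell_y)\le2\varepsilon^2r^{-2}d^{-3}$. The sum over all pieces is at most

$$C\int_{r(x)\le C2^Kr_0}\frac{\varepsilon^2\,dx}{r(x)^2}\int_{d\ge c}\frac{dy}{d^3}\le C\varepsilon^2(K+1).$$

This proves (11). ∎

### Proof of the theorem

We prove (a) under the weaker condition $|F|\le\exp\sum_j(1+|x_j-y_0|)^{-3}$.

Integration by parts in the Fourier integral gives, for every $p$,

$$|f(x+iy)|\le C_{*}(1+|x|)^{-p}(1+|y|)^p\sup_{q\in\operatorname{supp}\hat f}e^{-q\cdot y},$$

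with $C_*$ depending on $p$. By (2), every $q\in\operatorname{supp}\hat f$ satisfies

$$\sum_lq_l\cdot\xi(x_l)\ge\kappa\varepsilon K-C_*\sum_l\log(2+|x_l-x_0|).$$

Also $|\xi|\le C\varepsilon K$. Choose $p$ large and absorb the powers of $K$ into half of the exponential. This gives

$$|\varrho_{x_0}(\Phi X)|\le C_*e^{-\kappa\varepsilon K/2}\Big(\sum_j(1+|x_j-x_0|)^{-3}\Big)^{\ell_0}.$$

Hence $|\varrho_{x_0}(\Phi X)F|\le C_*e^{-\kappa\varepsilon K/2}e^\Omega$. Lemmas 1 and 3 yield

$$|\langle\varrho_{x_0}F\rangle|\le C_*\exp\big[-K\big(\kappa\varepsilon/2-\Lambda\varepsilon^2/T\big)\big].$$

Take $\varepsilon=T\kappa/4\Lambda$. Since $2^{K+1}r_0>R$, this proves (a) with $c_A=1/(16\Lambda\ln2)$.

For (b), take $x_0=x$, $y_0=y$ and $R=|x-y|/5$. The electrons outside $D$ contribute to $\overline{\varrho_y}$ a constant multiple of a function $F$ of the kind just treated. Those inside contribute at most $C_*(1+R)^{-p}\mathcal N_D$, for any $p$. By Lemma 2, $\langle\mathcal N_Q^2\rangle\le C_*$, so Cauchy–Schwarz makes this remainder negligible.

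For (c), choose $\hat f=1$ on $|q-G|\le|G|/4$, supported in $|q-G|\le|G|/2$. Then $\sum_je^{iq\cdot x_j}=\int\varrho_xe^{iq\cdot x}dx$, and we integrate (b).

Finally, set $B=0$ and let $\lambda\to0$ at fixed $N$. The potential energy is bounded below. By the Feynman–Kac formula and dominated convergence, the law of the positions converges in total variation to the classical Gibbs measure, the exchange terms being of relative order $\lambda$. Our constants are independent of $\lambda$, so (a)–(c) pass to the limit. ∎

### Discussion

Part (c) gives $S(G)/N\to0$ at a power rate, which is Mermin's conclusion for the Coulomb interaction in quantitative form. It also shows that at any $T>0$ the structure factor stays bounded at each sufficiently large wave vector. Part (a) says that neither a bounded pinning potential outside a disc nor knowledge of all the electron positions there can fix the phase of a density wave at its centre.

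For classical electrons with $\Gamma\ge1$, the exponent is a universal constant times $|G|^2/(n\Gamma)$. Harmonic theory predicts $T|G|^2/4\pi\mu_s$, with shear modulus $\mu_s\approx0.245$ in our units [19], or about $26/\Gamma$ at the first Bragg peak. Our bound thus has the predicted dependence on temperature, density and wave vector. We have not computed $c_A$ and do not claim that it is sharp.

The theorem is an upper bound. It does not show that the power law is attained in the solid. Nor does it constrain the bond-orientational order parameter, whose total wave vector is zero. The long-range orientational order indicated in [3], and the existence of a hexatic phase, are compatible with our result but are not proved here.
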